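\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\newcommand{\cpb}{\overline{\C P}{}^{2}}
\newtheorem{thr}{Theorem}[section]
\newtheorem{lm}[thr]{Lemma}
\newtheorem{pr}[thr]{Proposition}
\begin{document}
\title[The Gromov norm and symplectic packings]{The Gromov norm and symplectic packings of $4$-manifolds with $b^{+}>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\bf Abstract.} We show that volume is not the only obstruction to packing a closed symplectic $4$-manifold with $b^{+}>1$ by balls. For every $N$ we construct a symplectically aspherical $4$-manifold in which $N$ disjoint symplectic balls, of any sizes, cover less than $49/50$ of the volume. The same holds for all cohomologous forms. This answers in the negative a question of T.-J.~Li on the symplectic cone of a blow-up. The obstruction is an inequality between the Gromov norm and the canonical class. It comes from Seiberg--Witten theory over a parameter space of dimension $b^{+}-1$, and it is not implied by Taubes' constraints on any finite cover.

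\section{Introduction}

A packing of a closed symplectic $4$-manifold $(X,\beta)$ by closed balls of capacities $\lambda_{1},\dots,\lambda_{N}$ gives a symplectic form on $X\#N\cpb$ in the class $\beta-\sum\lambda_{i}E_{i}$ (\cite{MP}). The balls cover the fraction $\sum\lambda_{i}^{2}/\beta^{2}$ of the volume. When $b^{+}=1$ the classes that occur are known (\cite{Bi}, \cite{Mc3}, \cite{LL2}). Apart from volume, the only obstructions come from exceptional spheres, and these restrict the balls only if $X$ is rational or ruled.

When $b^{+}>1$ a symplectic class must satisfy Taubes' constraints \cite{T1}, and Li and Liu conjectured in \cite{LL2} that these suffice. Vidussi \cite{V} disproved this on products of a circle with a $3$-manifold, using the Thurston norm and Kronheimer's genus bound \cite{K1}. For such products the missing information is recovered from Taubes' constraints on finite covers (\cite{FV}). None of these conditions bounds the size of a ball: on a blow-up and on its covers they only require $\lambda_{i}>0$. Accordingly Li asked the following in \cite[Section 3.3]{Li}.

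\smallskip
\noindent{\bf Question}: Let $b^{+}(X)>1$, let $\beta$ be a symplectic class, and let $\lambda_{i}>0$ satisfy $\sum\lambda_{i}^{2}<\beta^{2}$. Is $\beta-\sum\lambda_{i}E_{i}$ a symplectic class on the blow-up?
\smallskip

The answer is positive for tori, $K3$ surfaces and elliptic surfaces of positive Euler number (\cite{LMS}, \cite{EV}, \cite{DL}). We know of no earlier closed example with $b^{+}>1$ in which there is an obstruction other than volume. We will prove the following.

\begin{thr}\label{main}
For every $N$ there is a closed symplectic $4$-manifold $(X,\beta)$, with $b^{+}>1$ and with $\beta$ vanishing on $\pi_{2}(X)$, such that the class $\beta-\sum_{i=1}^{N}\lambda_{i}E_{i}$, $\lambda_i>0$, contains no symplectic form on $X\#N\cpb$ when
\[ \textstyle\sum\lambda_{i}^{2}\geq\frac{49}{50}\,\beta^{2}. \]
In particular, for any symplectic form on $X$ cohomologous to $\beta$, any $N$ disjoint closed symplectic balls cover less than $49/50$ of the volume.
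\end{thr}

The role played in \cite{V} by the Thurston norm is taken here by the Gromov norm $\|\cdot\|$. Theorem \ref{main} rests on an inequality for classes of square zero.

\begin{thr}\label{null}
Let $M$ be a closed $4$-manifold with $b^{+}=h+2\geq3$, and let $\omega_{s}$, $0\leq s\leq1$, be a path of symplectic forms with canonical class $K$. Assume that $\omega_{s}$ is independent of $s$ on a connected open set containing disjoint, homologically independent symplectic tori $F_{0},\dots,F_{h}$ of square zero and areas $a_{0},\dots,a_{h}$. Let $A,D\in H^{2}(M;\R)$ satisfy
\[ A^{2}=0,\qquad A\cdot F_{j}=a_{j},\qquad D^{2}>0,\qquad D\cdot F_{j}=0, \]
and $A\cdot E>0$ for every exceptional class $E$. If
\begin{equation}\label{cross}
\omega_{0}\cdot A<0,\qquad\omega_{1}\cdot A<0,\qquad\omega_{1}\cdot D<A\cdot D<\omega_{0}\cdot D,
\end{equation}
then
\[ \|A\|\leq4K\cdot A+8\textstyle\sum_{j}a_{j}. \]
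\end{thr}

For $b^{+}=1$, wall crossing produces pseudoholomorphic curves near large multiples of a null class, and adjunction bounds their genus. For $b^{+}>1$ the corresponding invariants vanish, and the wall can only be linked by a family of dimension $b^{+}-1$. We build such a family by blowing up a great many small balls near the tori and moving them from one torus to another. The resulting curves have large genus, but stretching a neck shows that the excess genus lies near the tori, where it does not contribute to the norm.

Seiberg--Witten theory for families of symplectic forms goes back to Kronheimer \cite{K2} and Li--Liu \cite{LL1}. Forcing a curve to split off by pushing multiple points towards it is a familiar device in the theory of linear systems (see \cite{CM}). Our examples use the knot surgery of Fintushel and Stern \cite{FS}. We have not been able to decide the Question for K\"ahler surfaces or for simply connected manifolds.

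\section{The Gromov norm and pseudoholomorphic curves}

We identify $H^{2}$ and $H_{2}$, and use the same symbol for a form or a surface and for its class. The Gromov norm $\|\cdot\|$ is the $\ell^{1}$ seminorm on $H_{2}(M;\R)$ (\cite{Gr}). Continuous maps do not increase it. The fundamental class of a surface of genus $g\geq1$ has norm $4g-4$, and spheres have norm zero. On the product of a circle with a $3$-manifold it is twice the Thurston norm of the K\"unneth component (\cite{Ga}).

Let $(M,\omega)$ be a closed symplectic $4$-manifold, and put
\[ \iota(e)=\tfrac12(e^{2}-K\cdot e). \]
A {\it $J$-curve} is a finite sum of simple connected $J$-holomorphic curves with positive multiplicities. We call $J$ {\it good} if $\iota(C)\geq0$ for every simple connected curve $C$.

A simple curve of genus $g$ has index $2(g-1-K\cdot C)$, which is even, and is at most $2\iota(C)$ by adjunction. Hence every member of a generic {\it path} of compatible structures is good. If we only perturb on an open set, the inequality holds for the curves meeting that set. For good $J$, adjunction shows that a simple curve of negative square is an exceptional sphere.

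When $b^{+}>1$ there are finitely many exceptional classes, and there is no embedded symplectic sphere of nonnegative square (\cite{Mc1}, \cite{Mc2}). Moreover, an embedded torus $F$ of square zero pairs trivially with all basic classes, by the adjunction inequality. Thus $K\cdot F=0$, and $E\cdot F=0$ for every exceptional class $E$.

\begin{lm}\label{genus}
Let $b^{+}>1$ and let $J$ be good. If $e$ is represented by a $J$-curve and $e\cdot E>0$ for all exceptional classes $E$, then
\[ \|e\|\leq4\big(\iota(e)+K\cdot e\big). \]
\end{lm}
\noindent{\bf Proof}: Write $e=e'+Z$, where $Z=\sum m_{j}E_{j}$ collects the exceptional components and $e'=\sum n_{i}C_{i}$ has $C_{i}^{2}\geq0$. No $C_{i}$ is an embedded sphere, so adjunction gives $\|C_{i}\|\leq2(C_{i}^{2}+K\cdot C_{i})$. By positivity of intersections, $\|e\|\leq2(e'^{2}+K\cdot e')$. Finally
\[ e'^{2}=e^{2}-e\cdot Z-e'\cdot Z\leq e^{2}-\textstyle\sum m_{j},\qquad K\cdot e'=K\cdot e+\sum m_{j}. \]
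Hence $\|e\|\leq2(e^{2}+K\cdot e)$, which is the claim. \qed

\smallskip
We will often use inflation (\cite{Mc3}). If $S$ is an embedded symplectic surface of nonnegative square, there is a path of symplectic forms in the classes $\omega+tS$, $t\geq0$, equal to $\omega$ outside a given neighbourhood of $S$.

\section{Basic classes and families of monopoles}

We need the following results of Taubes (\cite{T1}, \cite{T2}).

\begin{thr}[Taubes]\label{taubes}
Let $(M,\omega)$ be a closed symplectic $4$-manifold with $b^{+}>1$.

{\rm(a)} $K$ is the unique real basic class having maximal pairing with $\omega$.

{\rm(b)} If $2e-K$ is basic and $J$ is generic, then $e$ is represented by a $J$-curve with disjoint embedded components $C$ satisfying $C^{2}=K\cdot C$. Only tori of square zero occur with multiplicity greater than one.
\end{thr}

An almost K\"ahler structure $(\sigma,J)$ determines a metric and a canonical connection $B_{0}$ on $K^{-1}$. For the spin$^{c}$ structure with Chern class $2e-K$, consider the equations
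\begin{equation}\label{sw}
D_{B}\psi=0,\qquad iF_{B}^{+}=iF_{B_{0}}^{+}+r\sigma-q(\psi),\qquad r\geq0.
\end{equation}
Taubes' convergence theorem \cite{T2} says that solutions with $r\to\infty$ yield a $J$-curve in the class $e$. Its estimates are uniform over compact families of almost K\"ahler structures. So $(\sigma,J)$ may vary along a convergent sequence, and the curve is then holomorphic for the limit.

Write $|\cdot|$ for the $L^{2}$ norm. The Weitzenb\"ock formula gives, as in \cite{W},
\begin{equation}\label{weitz}
|q(\psi)|\leq r|\sigma|+\kappa,\qquad\kappa:=|F_{B_{0}}|+c_{0}|{\rm scal}|,
\end{equation}
where $c_{0}$ is universal. Let $e^{+}$ be the self-dual part of the harmonic representative of $e$. The next lemma is a form of the family wall crossing formula of \cite{LL1} which involves only symplectic forms.

\begin{lm}\label{link}
Let $(\sigma_{z},J_{z})$ be a family of almost K\"ahler structures on $M$, parametrized by a closed ball $P$ of dimension $b^{+}-1$. Let $e$ be an integral class with $e^{2}>0$ whose Dirac operator has positive index. Assume that
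\begin{enumerate}
\item[(i)] $4\pi\,\sigma_{z}\cdot e<-\kappa_{z}|\sigma_{z}|$ for $z\in\partial P$;
\item[(ii)] $4\pi|e^{+}|>\kappa_{z}$ for $z\in P$;
\item[(iii)] there is a positive semidefinite subspace $V\subset e^{\perp}$ of dimension $b^{+}-1$ such that the map $P\to V^{*}$, $z\mapsto\sigma_{z}|_{V}$, is nonzero and of odd degree on $\partial P$, and $\sigma_{z}\cdot e>0$ at its zeros.
\end{enumerate}
Then $e$ is represented by a $J_{z}$-curve for some $z$.
\end{lm}
\noindent{\bf Proof}: Consider \eqref{sw} over $P_{R}=P\times[0,R]$. Pairing the second equation with $\sigma$ and using \eqref{weitz} gives $4\pi\,\sigma\cdot e\geq-\kappa|\sigma|$. At $r=0$, projection to harmonic forms gives $4\pi|e^{+}|\leq\kappa$. So there are no solutions over $\partial P\times[0,R]$ or over $P\times\{0\}$.

Reducible solutions occur at the zeros of the self-dual harmonic form $\Phi=r\sigma_{z}-4\pi e^{+}$. The space $\R e\oplus V$ is positive semidefinite of dimension $b^{+}$, so pairing with it trivializes the bundle of self-dual harmonic forms. On the side and bottom of $P_{R}$ we have $\Phi\cdot e<0$. On the top, $\Phi/R$ is close to $\sigma_{z}$ for large $R$. Counting preimages of the positive $e$-axis and using (iii), we see that $\Phi$ has odd degree on $\partial P_{R}$.

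Suppose there are no solutions on the top either. Impose the Coulomb gauge and fix the harmonic part of the connection. The equations become an $S^{1}$-equivariant Fredholm map of index $2d$, where $d\geq1$ is the complex index of the Dirac operator. Its zero set is compact and lies over the interior of $P_{R}$. After a small equivariant perturbation it is a closed $2d$-manifold with a semifree circle action having an odd number of isolated fixed points. Remove small balls around these points and divide by $S^{1}$. We obtain a null-cobordism of an odd number of copies of $\C P^{d-1}$ with its Hopf bundle. This is impossible, as one sees by evaluating $c_{1}^{d-1}$ mod $2$.

Hence there are solutions with $r=R$ for all large $R$, and the convergence theorem applies. \qed

\section{Relation between the norm and the canonical class}

In this section we prove Theorem \ref{null}. Number the tori so that $a_{0}$ is the smallest area. We will choose constants
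\[ \delta,\quad 1/T,\quad\gamma,\quad1/m,\quad\varepsilon,\quad\rho \]
in this order, each small compared with the previous ones, with $m$ an integer. The parameters of the family are $(s,t)\in P_{0}=[0,1]\times[-T,T]^{h}$.

\medskip\noindent{\it Step 1: tubes and necks.}
For $1\leq j\leq h$ choose a parallel copy $F_{j}'$ of $F_{0}$ and an arc from $F_{j}$ to $F_{j}'$. We take these disjoint for different $j$, and inside the set where $\omega_{s}$ is constant. The letter $G$ will denote any of the $2h$ tori $F_{j},F_{j}'$ with $j\geq1$, and $a_{G}$ its area. Each $G$ has a neighbourhood $G\times\Delta$, its {\it tube}, with form
\[ \varphi_{G}+dx\wedge d\theta,\qquad0\leq x\leq4x_{0},\quad\theta\in\R/\Z. \]
Give $G$ the metric of a flat square torus. Give the disc $\Delta$ a smooth metric $f^{-1}dx^{2}+f\,d\theta^{2}$, where $f=f(x)$ equals $1$ near $x_{0}$.

Extend this K\"ahler structure along the arcs, by Darboux's theorem, and then to a generic path $J_{s}$ of $\omega_{s}$-compatible structures. A curve contained in the K\"ahler region has class in the span of the $F_{j}$, so it has $\iota=0$. Hence every $J_{s}$ is good.

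We now modify each tube in two ways. First, we change $f$ near $2x_{0}$, smoothly in $\rho\geq0$, so that $f=(x-2x_{0})^{2}+\rho$ there. The Gauss curvature $-f''/2$ stays bounded as $\rho\to0$, while the conformal length on both sides of $2x_{0}$ becomes infinite. At $\rho=0$ the outer region is isomorphic to $(M\setminus\bigcup G,J_{s})$, and each inner region $\{x<2x_{0}\}$ is isomorphic to $G\times\C$.

Second, we insert into $\Delta$, at $x=x_{0}$, a flat cylinder of area $W_{G}/a_{G}$, where
\[ W_{F_{j}}=2T-t_{j},\qquad W_{F_{j}'}=2T+t_{j}. \]
This adds $\sum(W_{G}/a_{G})G$ to the symplectic class. The sum $W=\sum W_{G}=4hT$ is independent of $t$.

\medskip\noindent{\it Step 2: small balls.}
The open unit cube in $\R^{4}$ contains two disjoint closed symplectic balls of capacity $1-\gamma$ (\cite{Tr}). Shrinking them and moving them into standard position gives a {\it model path} of almost K\"ahler structures on the twice blown-up cube, all flat near the boundary. It starts at a small K\"ahler blow-up of the flat cube, and ends with exceptional spheres of area $1-\gamma$.

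Tile the inserted part of each tube, up to volume $O(\varepsilon)$, by cubes of side $\varepsilon$. Order the cubes in layers, starting from the inner end. In the first
\[ (1-\gamma)W_{G}\,\varepsilon^{-4}+O(1) \]
cubes put the end of the model path, rescaled. Its exceptional spheres have area $\lambda=(1-\gamma)\varepsilon^{2}$.

As $t_{j}$ increases, we transfer pairs of blow-ups from $F_{j}$ to $F_{j}'$, one pair at a time. In the last occupied cube of $F_{j}$ we run the model path backwards, and then shrink the two K\"ahler blow-ups to a very small size, chosen after $\rho$. The two points travel out of the tube and along the arc to the first empty cube of $F_{j}'$. There we reverse the procedure. A cube is {\it occupied} when its structure is at a noninitial point of the model path. At any time at most $2h$ of the points lie outside the occupied cubes.

This gives a family $(\hat\omega,\hat J)$ over $P_{0}$ on $\hat M=M\#\nu\cpb$. Let $\nu_{G}$ be the number of points in occupied cubes of $G$. Then, as $\varepsilon\to0$,
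\begin{equation}\label{count}
\tfrac12\nu_{G}\lambda^{2}=(1-\gamma)^{3}W_{G}+o(1),\qquad\nu-2h\leq\textstyle\sum\nu_{G}\leq\nu.
\end{equation}

Let $Y_{G}$ be the inner region at $\rho=0$, with only the occupied cubes blown up, compactified by a torus at infinity. It is a blow-up of $G\times\C P^{1}$, and its almost complex structure depends only on the single parameter $t_{j}$. We can therefore make this structure good for all $t_{j}$ by a small perturbation in the occupied cubes, independent of $\rho$. Indeed, a curve missing those cubes is a holomorphic curve in $G\times\C P^{1}$, and such curves have $\iota\geq0$.

\medskip\noindent{\it Step 3: the class.}
Put $k=m/\lambda$ and $c_{j}=F_{j}/a_{j}-F_{0}/a_{0}$. Choose an integral class
\[ e_{0}=k\big(A+2T\textstyle\sum c_{j}\big)+O(1). \]
The class in brackets has square zero, so $\iota(e_{0})=O(k)$. Set
\[ e=e_{0}+\ell F_{0},\qquad\hat e=e-m\textstyle\sum_{i=1}^{\nu}E_{i},\qquad d_{j}=e\cdot F_{j}=ka_{j}+O(1). \]
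We also write $d_{G}=e\cdot G$. We have
\[ \iota(\hat e)=\iota(e_{0})+\ell d_{0}-\tfrac12\nu m(m+1), \]
and the Dirac index differs from $\iota(\hat e)$ by a constant depending only on $M$. Let $\ell$ be the least integer making this index positive. Then
\begin{equation}\label{index}
-O(1)\leq\iota(\hat e)\leq d_{0}+O(1).
\end{equation}
Since $\nu$ has order $k^{2}$, we get $\hat e^{2}=2\iota(\hat e)+K\cdot e+m\nu>0$.

Write $u\approx u'$ if $|u-u'|\leq C_{T}(\gamma+1/m)+o(1)$, with $C_T$ independent of $\gamma$, $m$ and $\varepsilon$. By \eqref{count} and \eqref{index}, $\ell a_{0}/k\approx W$. The cylinder and the balls in the tube of $G$ contribute to $\hat\omega\cdot\hat e/k$ the amount
\begin{equation}\label{tube}
\frac{W_{G}d_{G}}{a_{G}k}-\nu_{G}\lambda^{2}\approx-W_{G}.
\end{equation}
Since $\omega_{s}\cdot c_{j}=0$, it follows that
\begin{equation}\label{area}
\hat\omega\cdot\hat e/k\approx\omega_{s}\cdot A.
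\end{equation}

\medskip\noindent{\it Step 4: the boundary of the family.}
The $F_{j}$ are independent in homology. So for $j\geq1$ there is a closed $2$-form $\eta_{j}$ on $M$ which equals $\omega_{s}$ near the tube of $F_{j}$ and vanishes near the other $2h-1$ tubes.

Define a closed form $\hat\eta_{j}$ on $\hat M$ to be $\hat\omega$ on the modified tube of $F_{j}$, zero on the other tubes, and the pull-back of $\eta_{j}$ elsewhere. As a travelling point leaves the tube of $F_{j}$, we interpolate linearly near it between $\hat\omega$ and the pull-back. The $C^{0}$ norm of $\hat\eta_{j}$ is bounded independently of all our constants. By \eqref{tube},
\[ \hat\eta_{j}\cdot\hat e/k\approx\eta_{j}\cdot A+2T-W_{F_{j}}=\eta_{j}\cdot A+t_{j}. \]

Let $P$ be $P_{0}$ with a collar $\partial P_{0}\times[0,1]$ attached. Put $\sigma=\hat\omega$ on $P_{0}$, and on the collar put
\[ \sigma=\hat\omega-u\,\delta\sum_{j}\frac{t_{j}}{T}\,\hat\eta_{j},\qquad0\leq u\leq1. \]
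For small $\delta$ these forms are symplectic, and polar decomposition gives compatible structures extending $\hat J$. By \eqref{area}, at $u=1$ we have
\[ \sigma\cdot\hat e/k\approx\omega_{s}\cdot A-\delta\sum_{j}\frac{t_{j}}{T}\,\eta_{j}\cdot A-\frac{\delta}{T}\sum_{j}t_{j}^{2}. \]
On the faces $s=0,1$ the right side is negative for small $\delta$, by \eqref{cross}. On the faces $t_{j}=\pm T$ it is negative for large $T$. Thus there is $c>0$, independent of $\gamma,m,\varepsilon,\rho$, with
\begin{equation}\label{neg}
\sigma\cdot\hat e\leq-ck\quad\text{on }\partial P.
\end{equation}
For small $\delta$, the form at $u=1$ tames the almost complex structures at all values of $u$. So $\hat e$ is not represented by a curve anywhere on the collar.

\medskip\noindent{\it Step 5: existence of a curve.}
We check the hypotheses of Lemma \ref{link} for $\hat e$. In dimension four the $L^{2}$ norm of curvature is scale invariant. So each occupied cube and each travelling point contributes a bounded amount to $\kappa^{2}$. The rest of $\hat M$ has bounded curvature and bounded volume. Hence
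\[ \kappa\leq C(\sqrt{\nu}+1)\leq C'(k/m+1), \]
with $C,C'$ independent of $m,\varepsilon,\rho$. Since $|\sigma|$ is bounded in the same sense, \eqref{neg} gives (i) for large $m$.

Let $\tau$ be a fixed Thom form of $F_{1}$ supported near $x=3x_{0}$. Since $\hat e^{2}>0$, the harmonic representative of $\hat e$ has norm at most $\sqrt2\,|\hat e^{+}|$. Hence $\sqrt2\,|\hat e^{+}|\geq d_{1}/|\tau|$, and (ii) follows for large $m$.

For (iii), let $V$ be spanned by
\[ v=D-\frac{e\cdot D}{d_{0}}F_{0},\qquad c_{j}'=\frac{k}{d_{j}}F_{j}-\frac{k}{d_{0}}F_{0}\quad(1\leq j\leq h). \]
It is positive semidefinite, orthogonal to $\hat e$, and of dimension $h+1$. On $\partial P$,
\[ \sigma\cdot v=(\omega_{s}-A)\cdot D+O(\delta)+o(1),\qquad\sigma\cdot c_{j}'=-\delta t_{j}/T+o(1). \]
By \eqref{cross}, each of these coordinates has opposite signs on the corresponding pair of opposite faces. So the degree is $\pm1$.

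Modulo its radical, $V^{\perp}$ has positive index one. It contains the null class $F_{0}$ and the positive class $\hat e$, with $\hat e\cdot F_{0}>0$. If it also contains $\sigma$, then $\sigma\cdot F_{0}=a_{0}>0$ places $\sigma$ in the same half of the positive cone as $\hat e$. Hence $\sigma\cdot\hat e>0$, which proves (iii).

For every small $\rho>0$ we thus obtain a curve $\Gamma_{\rho}$ in the class $\hat e$, at some parameter in $P_{0}$.

\medskip\noindent{\it Step 6: stretching the necks.}
Let $\rho\to0$ with all other constants fixed, along a sequence for which the parameters converge to some $(s,t)$. The areas of the $\Gamma_{\rho}$ are bounded. We blow down the points which, at $(s,t)$, are not in occupied cubes. Near such a point the structure is an ordinary complex blow-up, or converges to one; in the latter case we blow down after taking the limit.

By compactness for pseudoholomorphic currents (\cite[Section 3]{T3}), a subsequence converges away from the necks. On either side of a neck the limit is a holomorphic curve in the product of $G$ with a punctured disc. It has finite $\varphi_{G}$-area and has degree $d_{G}$ over the disc, so it extends across the puncture by Bishop's theorem. We obtain a $J_{s}$-curve $\Gamma$ in $M$, and a curve $Z_{G}$ in each $Y_{G}$.

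Let $S$ be the class of $\C P^{1}$ in $Y_{G}$, and put $l_{G}=Z_{G}\cdot S$. Pairing with compactly supported forms gives $Z_{G}\cdot G=d_{G}$ and $Z_{G}\cdot E_{i}=m$. Every class on $M$ has a representative which is a constant multiple of $\varphi_{G}$ on each tube, and $\varphi_{G}$ is nonnegative on complex lines in the neck. Therefore
\begin{equation}\label{split}
\Gamma=e-\textstyle\sum\ell_{G}G\qquad\text{with }\ell_{G}\geq l_{G}.
\end{equation}

We claim that
\begin{equation}\label{inner}
(l_{G}+1)\,d_{G}\geq\tfrac12\nu_{G}\,m(m+1).
\end{equation}
The exceptional classes of $Y_{G}$ are $E_{i}$ and $S-E_{i}$. Let $Z'$ be $Z_{G}$ with its exceptional components removed, and let $n_{i}$ be the multiplicity of $S-E_{i}$ in $Z_{G}$. Then
\[ Z'\cdot S=l_{G},\qquad d':=Z'\cdot G=d_{G}-\textstyle\sum n_{i}\geq0,\qquad m_{i}:=Z'\cdot E_{i}\geq\max(m-n_{i},0). \]
The components of $Z'$ have nonnegative square and nonnegative $\iota$. Hence
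\[ 0\leq\iota(Z')=(l_{G}+1)d'-\tfrac12\textstyle\sum m_{i}(m_{i}+1). \]
Since $\frac12m_{i}(m_{i}+1)\geq\frac12m(m+1)-mn_{i}$, this gives
\[ \tfrac12\nu_{G}\,m(m+1)\leq(l_{G}+1)d'+m(d_{G}-d')\leq\max(l_{G}+1,m)\,d_{G}. \]
Now $\nu_{G}$ has order $k^{2}$ and $d_{G}$ has order $k$. So for small $\varepsilon$ the maximum is $l_{G}+1$, which proves \eqref{inner}.

\medskip\noindent{\it Step 7: conclusion.}
By \eqref{count}, \eqref{index}, \eqref{split} and \eqref{inner},
\[ \iota(\Gamma)=\iota(\hat e)+\tfrac12\nu m(m+1)-\textstyle\sum\ell_{G}d_{G}\leq d_{0}+\sum d_{G}+O(1). \]
As $a_{0}$ is the smallest area, the right side is at most $2k\sum_{j}a_{j}+O(1)$.

The class of $\Gamma$ is $kA+O(1)$ modulo the span of the $F_{j}$. The Gromov norm vanishes on this span, and so do the pairings with $K$ and with the exceptional classes of $M$. Hence Lemma \ref{genus} applies for large $k$, and gives
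\[ k\|A\|\leq4k\,K\cdot A+8k\textstyle\sum_{j}a_{j}+O(1). \]
Letting $\varepsilon\to0$, that is $k\to\infty$, completes the proof of Theorem \ref{null}. \qed

\section{Symplectic classes of small square}

We now derive a statement about a single symplectic form. The path required by Theorem \ref{null} will be produced on a blow-up.

\begin{pr}\label{single}
Let $(M,\omega)$ be a closed symplectic $4$-manifold with $b^{+}=h+2\geq3$. Let $F_{0},\dots,F_{h},D$ be disjoint connected symplectic surfaces. Assume that the $F_{j}$ are homologically independent tori of square zero and areas $a_{j}$, and that $n=D^{2}>0$. Let $x>0$, and let $\lambda$ be an integer multiple of $a_{0}$, with
\[ nx^{2}>\omega^{2},\qquad n\lambda>nx+\omega\cdot D. \]
Then
\[ \|\omega+xD\|\leq4K\cdot(\omega+xD)+4(n+1)\lambda+8\textstyle\sum_{j}a_{j}. \]
\end{pr}
\noindent{\bf Proof}: Near a parallel copy of $F_{0}$, the product of a circle with a connected closed braid gives a symplectic torus $H$ of square zero and area $\lambda$. It is disjoint from the given surfaces.

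Let $l=\lceil n/2\rceil$. Inflate along $H$ by inserting the product of $H$ with an annulus of area $l\lambda$. This product contains $l$ disjoint open cubes of side $\sqrt\lambda$. Hence it contains $2l$ disjoint closed balls of any capacity $\lambda'<\lambda$. Blowing them up gives a form $\omega_{1}$ in the class
\[ \omega+l\lambda H-\lambda'\textstyle\sum_{i=1}^{2l}E_{i},\qquad\text{of square }\ \omega^{2}+2l(\lambda^{2}-\lambda'^{2}). \]
Choose $\lambda'$ so close to $\lambda$ that $\omega_{1}^{2}<nx^{2}$ and $n\lambda'>nx+\omega\cdot D$.

Let $A=\omega_{1}+xD-yF_{0}$, with $y$ chosen so that $A^{2}=0$. Then $A\cdot F_{j}=a_{j}$. For an exceptional class $E$ we have $F_{0}\cdot E=0$, and $D\cdot E\geq0$ by positivity of intersections. So $A\cdot E>0$. From $(A-\omega_{1})^{2}=nx^{2}$ we get
\[ \omega_{1}\cdot A=\tfrac12(\omega_{1}^{2}-nx^{2})<0, \]
and clearly $\omega_{1}\cdot D<A\cdot D$.

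Now shrink the balls and move $n$ of them so that they are centred on $D$. The proper transform $\tilde D=D-\sum_{i\leq n}E_{i}$ is symplectic of square zero, and
\[ \tilde D\cdot A=\omega\cdot D+nx-n\lambda'<0,\qquad\tilde D\cdot D=n>0. \]
A large inflation along $\tilde D$ therefore gives a form $\omega_{0}$ with $\omega_{0}\cdot A<0$ and $\omega_{0}\cdot D>A\cdot D$.

The whole deformation from $\omega_{1}$ to $\omega_{0}$ can be performed away from the $F_{j}$ and from a set of arcs joining them. So Theorem \ref{null} applies on the blow-up. The canonical class pairs with $A$ to give $K\cdot(\omega+xD)+2l\lambda'$. Finally $\|\omega+xD\|\leq\|A\|$, since $A$ pushes forward to $\omega+xD$ modulo tori. \qed

\section{Representability of a class on the blow-up}

The proof of Theorem \ref{main} uses the manifolds described in the next statement, which will be constructed in Section \ref{constr}. Constants implied by $O(\epsilon)$ may depend on $q$.

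\begin{thr}\label{exist}
For every odd $q\geq3$ there is a closed $4$-manifold $X$ with $b^{+}=4q+5$ and with the following properties.

{\rm(a)} There are disjoint, homologically independent tori $R_{1},\dots,R_{4q+4}$ of square zero, and classes $K_{0},L$, with
\[ K_{0}^{2}=8q,\quad L^{2}=2q,\quad K_{0}\cdot L=K_{0}\cdot R_{j}=0,\quad L\cdot R_{1}=1,\quad L\cdot R_{j}=0\ \ (j>1). \]

{\rm(b)} The basic classes are $\pm K_{0}+2\sum\epsilon_{j}R_{j}$, with $\epsilon_{j}\in\{-1,0,1\}$.

{\rm(c)} There is a map from $X$ to a surface of genus $q+1$ which has degree $1$ on $L$ and degree $2$ on $K_{0}$.

{\rm(d)} For all small $\epsilon>0$ there is a symplectic form $\beta$ of class $L+O(\epsilon)$, which vanishes on $\pi_{2}(X)$ and is positive on $K_{0}$ and on each $R_{j}$.
\end{thr}

\noindent{\bf Proof of Theorem \ref{main}}: Take $q\geq10^{5}N$ and $\epsilon$ small. Suppose that $M=X\#N\cpb$ carries a symplectic form $\omega$ in the class $\beta-\sum\lambda_{i}E_{i}$, with
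\[ 0<\omega^{2}\leq\beta^{2}/50=q/25+O(\epsilon). \]
By the blow-up formula, (b) and Theorem \ref{taubes}(a), its canonical class is
\[ K=K_{0}+2\textstyle\sum R_{j}+\sum E_{i}. \]
The Cauchy--Schwarz inequality then gives
\begin{equation}\label{kom}
K\cdot\omega=2+\textstyle\sum\lambda_{i}+O(\epsilon)\leq2+\sqrt{2Nq}+O(\epsilon).
\end{equation}

The classes $2R_{j}-K$ and $2K_{0}-K$ are basic. Represent the $R_{j}$ and $K_{0}$ by $J$-curves as in Theorem \ref{taubes}(b), for a single generic $J$. These classes are orthogonal to the $E_{i}$, which by (b) are the only exceptional classes. So all components have nonnegative square. The classes are also mutually orthogonal, so any two components are disjoint or equal.

The components of the $R_{j}$ are tori of square zero, and they span a space of dimension at least $b^{+}-1$. Choose independent ones $F_{0},\dots,F_{h}$, where $h=b^{+}-2$, starting with a component $F_{0}$ of $R_{2}$. Then
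\[ a_{0}=O(\epsilon),\qquad\textstyle\sum a_{j}\leq\sum\beta\cdot R_{j}=1+O(\epsilon). \]
A positive semidefinite subspace has dimension at most $b^{+}$. Hence the curve representing $K_{0}$ has exactly one component $D$ of positive square, and its other components are tori. Thus
\[ n=D^{2}=K\cdot D=8q,\qquad\omega\cdot D\leq\beta\cdot K_{0}=O(\epsilon). \]

Take $x=0.071$. Then $8x^{2}>1/25$, so Proposition \ref{single} applies with some $\lambda=x+O(\epsilon)$. By (c),
\[ \|\omega+xD\|=\|\omega+xK_{0}\|\geq4q(1+2x)-O(\epsilon). \]
Together with \eqref{kom}, the proposition gives
\[ q(1+2x)\leq2+\sqrt{2Nq}+8qx+(8q+1)x+2+O(\epsilon), \]
that is,
\[ 0.006\,q\leq\sqrt{2Nq}+4.071+O(\epsilon). \]
This is false, because $\sqrt{2Nq}<0.0045\,q$ and $q\geq10^{5}$. The statement about packings follows by blowing up the balls. \qed

\medskip
\noindent{\bf Remarks:} 1. The excluded classes satisfy Taubes' constraints on every finite cover. Indeed, such a cover is a blow-up of a cover of $X$, and $\beta$ pulls back to a symplectic form there. By the blow-up formula the constraints reduce to $\lambda_{i}>0$.

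2. We have made no attempt to optimize the constants $49/50$ and $10^{5}$.

\section{Construction of the four-manifolds}\label{constr}

We now prove Theorem \ref{exist}. Let $\Sigma'$ be a surface of genus two with an area form $\mu$. Choose disjoint nonseparating simple closed curves $\alpha_{1},\alpha_{2},\alpha_{3}$ on it, with $\alpha_{1},\alpha_{2}$ independent and $\alpha_{3}=\alpha_{1}+\alpha_{2}$ in homology.

Let $\pi:\Sigma\to\Sigma'$ be the cyclic cover defined by a homomorphism to $\Z/q$ sending $\alpha_{1}$ and $\alpha_{2}$ to $1$. The genus of $\Sigma$ is $g=q+1$. Since $q$ is odd, each $\tilde\alpha_{i}=\pi^{-1}(\alpha_{i})$ is connected. The classes $\tilde\alpha_{1},\tilde\alpha_{2}$ are independent, and $\tilde\alpha_{3}=\tilde\alpha_{1}+\tilde\alpha_{2}$.

Give $X_{0}=\Sigma\times\Sigma'$ the form $\pi^{*}\mu\oplus(-\mu)$. This is a product of curves with $b^{+}=4g+1$. Its canonical class $K_{0}$ has square $8q$, and its basic classes are $\pm K_{0}$ (\cite{W}). The graph $L$ of $\pi$ is Lagrangian, so $L^{2}=2q$ and $K_{0}\cdot L=0$. The projection to $\Sigma$ has degree $1$ on $L$ and degree $2$ on $K_{0}$.

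\begin{lm}\label{tori}
There are $4g$ disjoint, homologically independent Lagrangian tori $R_{j}\subset X_{0}$ such that $R_{1}$ meets $L$ transversally in one point and the others miss $L$.
\end{lm}
\noindent{\bf Proof}: If $c\subset\Sigma$ is a simple closed curve disjoint from $\tilde\alpha_{i}$, then $c\times\alpha_{i}$ is a Lagrangian torus missing $L$. Such curves $c$ span $\tilde\alpha_{i}^{\perp}\subset H_{1}(\Sigma;\R)$.

The classes of these tori lie in $I=H_{1}(\Sigma;\R)\otimes\langle\alpha_{1},\alpha_{2}\rangle$, which has dimension $4g$. The intersection form of $\Sigma$ identifies $I^{*}$ with the space of linear maps $\phi:\langle\alpha_{1},\alpha_{2}\rangle\to H_{1}(\Sigma;\R)$. Such a map annihilates all our tori exactly when $\phi(\alpha_{i})\in\R\tilde\alpha_{i}$ for $i=1,2,3$. This forces $\phi$ to be a multiple of the transfer. So the tori span a hyperplane of $I$, and we choose a basis $R_{2},\dots,R_{4g}$ among them.

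Let $R_{1}=c\times\alpha_{1}$, where $c$ crosses $\tilde\alpha_{1}$ once. Orient it so that $L\cdot R_{1}=1$; it is then independent of the others. To make the tori disjoint, use for each of them a different nearby parallel copy of its second factor. \qed

\smallskip
The classes $L,R_{1},\dots,R_{4g}$ are independent. So a small perturbation $\omega'$ of the symplectic form makes all these surfaces symplectic, and we may arrange that $R_{1}$ meets $L$ orthogonally (\cite{Go}). Inflate along $L$, using a normal disc bundle in which $R_{1}$ is a fibre, and rescale. This gives forms of class $L+\epsilon\omega'$ for which all the $R_{j}$ are symplectic.

Let $X$ be the result of knot surgery \cite{FS} with the trefoil along every $R_{j}$. The exterior of a knot is a homology solid torus, and it maps to the solid torus with degree one relative to the boundary. Hence there is a degree one map $X\to X_{0}$ inducing an isomorphism of cohomology rings. This gives (a) and (c). It also shows that every class in $H^{2}(X;\R)$ vanishes on $\pi_{2}(X)$, because $X_{0}$ is aspherical.

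The knot surgery formula holds for homologically essential tori by Taubes' product formula \cite{T4}. It says that the Seiberg--Witten polynomial of $X$ is that of $X_{0}$ multiplied by
\[ \prod_{j}\big(t_{j}^{2}-1+t_{j}^{-2}\big),\qquad t_{j}=\exp R_{j}. \]
Since $K_{0}$ and the $R_{j}$ are independent, no terms cancel, and (b) follows.

The trefoil is fibered, so each surgery is a symplectic sum. We may take the fibres of the knot, and the normal discs that they replace, to have area at most $\epsilon$. The resulting form $\beta$ has class $L+\epsilon\omega'+\sum O(\epsilon)R_{j}$. This gives (d), and completes the proof of Theorem \ref{exist}. \qed

\smallskip
The surgery serves only to make the tori persist, through their Gromov invariants, in the complement of an unknown packing. On $X_{0}$ itself these invariants vanish. For this reason our argument does not settle the Question for products of curves, nor Li's conjecture on the symplectic cone of a minimal K\"ahler surface (\cite[Question 4.9]{Li}).

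\begin{thebibliography}{LMS}
\bibitem[Bi]{Bi} P. Biran, {\it Symplectic packing in dimension 4}, Geom. Funct. Anal. 7 (1997).
\bibitem[CM]{CM} C. Ciliberto, R. Miranda, {\it Degenerations of planar linear systems}, J. Reine Angew. Math. 501 (1998).
\bibitem[DL]{DL} J. Dorfmeister, T.-J. Li, {\it Symplectic classes on elliptic surfaces with positive Euler number}, arXiv:2507.20940.
\bibitem[EV]{EV} M. Entov, M. Verbitsky, {\it Unobstructed symplectic packing for tori and hyper-K\"ahler manifolds}, J. Topol. Anal. 8 (2016), and erratum.
\bibitem[FS]{FS} R. Fintushel, R. Stern, {\it Knots, links, and 4-manifolds}, Invent. Math. 134 (1998).
\bibitem[FV]{FV} S. Friedl, S. Vidussi, {\it Twisted Alexander polynomials detect fibered 3-manifolds}, Ann. of Math. 173 (2011).
\bibitem[Ga]{Ga} D. Gabai, {\it Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).
\bibitem[Go]{Go} R. Gompf, {\it A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).
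\bibitem[Gr]{Gr} M. Gromov, {\it Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).
\bibitem[K1]{K1} P. Kronheimer, {\it Minimal genus in $S^{1}\times M^{3}$}, Invent. Math. 135 (1999).
\bibitem[K2]{K2} P. Kronheimer, {\it Some non-trivial families of symplectic structures}, preprint (1997).
\bibitem[LMS]{LMS} J. Latschev, D. McDuff, F. Schlenk, {\it The Gromov width of 4-dimensional tori}, Geom. Topol. 17 (2013).
\bibitem[Li]{Li} T.-J. Li, {\it The space of symplectic structures on closed 4-manifolds}, Third International Congress of Chinese Mathematicians (2008); arXiv:0805.2931.
\bibitem[LL1]{LL1} T.-J. Li, A.-K. Liu, {\it Family Seiberg--Witten invariants and wall crossing formulas}, Comm. Anal. Geom. 9 (2001).
\bibitem[LL2]{LL2} T.-J. Li, A.-K. Liu, {\it Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^{+}=1$}, J. Differential Geom. 58 (2001).
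\bibitem[Mc1]{Mc1} D. McDuff, {\it The structure of rational and ruled symplectic 4-manifolds}, J. Amer. Math. Soc. 3 (1990).
\bibitem[Mc2]{Mc2} D. McDuff, {\it Immersed spheres in symplectic 4-manifolds}, Ann. Inst. Fourier 42 (1992).
\bibitem[Mc3]{Mc3} D. McDuff, {\it From symplectic deformation to isotopy}, in Topics in symplectic 4-manifolds, International Press (1998).
\bibitem[MP]{MP} D. McDuff, L. Polterovich, {\it Symplectic packings and algebraic geometry}, Invent. Math. 115 (1994).
\bibitem[T1]{T1} C. H. Taubes, {\it More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. 2 (1995).
\bibitem[T2]{T2} C. H. Taubes, {\it Seiberg Witten and Gromov invariants for symplectic 4-manifolds}, International Press (2000).
\bibitem[T3]{T3} C. H. Taubes, {\it The structure of pseudo-holomorphic subvarieties for a degenerate almost complex structure and symplectic form on $S^{1}\times B^{3}$}, Geom. Topol. 2 (1998).
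\bibitem[T4]{T4} C. H. Taubes, {\it The Seiberg--Witten invariants and 4-manifolds with essential tori}, Geom. Topol. 5 (2001).
\bibitem[Tr]{Tr} L. Traynor, {\it Symplectic packing constructions}, J. Differential Geom. 42 (1995).
\bibitem[V]{V} S. Vidussi, {\it Norms on the cohomology of a 3-manifold and SW theory}, Pacific J. Math. 208 (2003).
\bibitem[W]{W} E. Witten, {\it Monopoles and four-manifolds}, Math. Res. Lett. 1 (1994).
\end{thebibliography}

\end{document}
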